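\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}

\title{\bf Superdiffusion in the isotropic Heisenberg chain\\ from a non-local symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study spin transport in the spin-$1/2$ XXX Heisenberg chain at infinite temperature and zero magnetization. Simulations, experiments and hydrodynamic arguments indicate that it is superdiffusive, with the Kardar--Parisi--Zhang dynamical exponent $3/2$. We prove superdiffusion, with lower bounds that have the predicted exponent. The mean square displacement is at least of order $t^{4/3}$ in a time-averaged sense, and the width of the dynamical structure factor is at least of order $|k|^{3/2}$ at every wave number. We also prove that the spin Drude weight vanishes and that the mean square displacement is $O(t^{12/7})$. The proofs have two ingredients: i) a non-local similarity transformation, taken from the Quantum Inverse Scattering Method, which moves a boundary term from one end of the chain to the other; ii) exact formulas for its action on the current, valid for an auxiliary spin of any size. No Bethe ansatz or hydrodynamic assumption is used. An upper bound with the predicted exponent remains open.
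\end{abstract}

\section{Introduction}

In one dimension a conserved quantity may spread faster than diffusion allows without being carried ballistically. For stochastic particle systems such anomalous behaviour can be proved. The standard example is the asymmetric exclusion process, whose diffusivity grows like $t^{1/3}$ \cite{LQSY,BS}. Much less is known for Hamiltonian dynamics, where there is no noise to work with.

\medskip
The most studied quantum example is the \emph{isotropic Heisenberg chain} at high temperature. Anomalous spin transport was found numerically in \cite{Znidaric,LZP17}, and the two-point function was matched with the Kardar--Parisi--Zhang (KPZ) scaling form in \cite{LZP19}. The exponent has since been measured in a magnetic compound, in cold atoms and on a quantum processor \cite{Scheie,Wei,Rosenberg}. It is explained by generalized hydrodynamics \cite{IDMP,GV}; see \cite{BGI} for a review. That explanation relies on the thermodynamic Bethe ansatz and on hydrodynamic assumptions. To our knowledge, no power-law superdiffusive bound has been derived from the microscopic dynamics without such assumptions.

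\medskip
In this paper we prove such a bound, and it has the \emph{KPZ exponent}. Let $\Sigma(t)$ be the second moment in space of the spin--spin correlation function at time $t$. Diffusion corresponds to $\Sigma(t)\sim t$, ballistic transport to $\Sigma(t)\sim t^2$, and the prediction is $\Sigma(t)\sim t^{4/3}$. We show that for all $t\ge1$
\begin{equation}\label{eq:intro}
\int_0^t\frac{\Sigma(\tau)}{\tau^2}\,d\tau\ \ge\ \frac{t^{1/3}}{14}
\qquad\text{and}\qquad
\Sigma(t)\ \le\ 22\,t^{12/7}.
\end{equation}
Spin transport is therefore neither diffusive nor ballistic.

\medskip
The method comes from the solution of the open harmonic process by Frassek and Giardin\`a \cite{FG}. They extract from the Quantum Inverse Scattering Method a non-local operator whose commutator with the bulk XXX Hamiltonian telescopes to the two ends of the chain. They then use it to build a similarity transformation between chains with different boundary terms, which gives a non-equilibrium steady state. We apply the same mechanism to a question about bulk dynamics, which is not considered there. Boundary terms do not affect bulk correlation functions. Hence a unitary transformation that changes only the boundary terms maps the spin current to a new operator with \emph{the same autocorrelation function}. Comparing the two operators constrains this function.

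\medskip
The transformation we use is easy to describe. An auxiliary spin of size $s$ travels along the chain and scatters once off each site. Three facts can be checked exactly:
\begin{itemize}
\item the current is changed by the time derivative of an explicit operator $A$, which is the auxiliary spin summed over its positions;
\item per site, the overlap of $A$ with the current is of order $s$, and its squared norm is of order $s^4$;
\item for large $s$, the transformed current is almost orthogonal to the original one.
\end{itemize}
The first two facts, with $s$ of order $t^{1/3}$, give the lower bound in \eqref{eq:intro}. The upper bound follows by sending many auxiliary spins through the chain and using the third.

\paragraph{Organization of the article.}
Section~\ref{sec:model} contains the definitions, the results and a comparison with earlier work. The transformation is constructed in Section~\ref{sec:alg}. In Section~\ref{sec:seq} we iterate it and take the thermodynamic limit. The results are proved in Section~\ref{sec:proofs}.

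\section{Model and results}\label{sec:model}

Each site $x\in\mathbb Z$ carries a spin $1/2$ with Pauli matrices $\vec\sigma_x=(\sigma_x^1,\sigma_x^2,\sigma_x^3)$. The normalized trace $\langle\cdot\rangle$ is the state at infinite temperature and zero magnetization. For operators $O,O'$ we write
\[
(O,O')=\langle O^*O'\rangle,\qquad \|O\|^2=(O,O),
\]
and we denote the operator norm by $\|O\|_\infty$.

\subsection{Model definition}

\begin{definition}[The dynamics]
Let $P_{x,x+1}=\frac12(1+\vec\sigma_x\cdot\vec\sigma_{x+1})$ be the permutation of the sites $x$ and $x+1$, and let $H_{[a,b]}=\sum_{x=a}^{b-1}P_{x,x+1}$. The time evolution of a local operator $O$ is
\[
O(t)=\lim_{M\to\infty}e^{\ii tH_{[-M,M]}}\,O\,e^{-\ii tH_{[-M,M]}} .
\]
\end{definition}

\begin{remark}[Existence of the dynamics]
The limit exists by the Lieb--Robinson bound \cite{LR,NOS}, which we use in the following form. Consider a chain of finite-dimensional quantum systems whose Hamiltonian is a sum of on-site and nearest neighbour terms of operator norm at most $h$. Let $O$ be supported on two adjacent sites, and let $O_r(t)$ be its evolution under the terms supported within distance $r$ of these sites. Then
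\begin{equation}\label{eq:LR}
\|O(t)-O_r(t)\|_\infty\le c\,\|O\|_\infty\,e^{v|t|-r},
\end{equation}
where $c$ and $v$ depend only on $h$.
\end{remark}

A computation with Pauli matrices gives
\begin{equation}\label{eq:cross}
\vec\sigma_x\times\vec\sigma_{x+1}=\ii[P_{x,x+1},\vec\sigma_{x+1}]=\ii(\vec\sigma_x-\vec\sigma_{x+1})P_{x,x+1}.
\end{equation}
The spin current $j_x=(\vec\sigma_x\times\vec\sigma_{x+1})^3$ therefore satisfies
\begin{equation}\label{eq:cont}
\frac{d}{dt}\sigma^3_x(t)=j_{x-1}(t)-j_x(t).
\end{equation}
The operators $j_x$ are mutually orthogonal, with $\|j_x\|^2=2$. Each has zero partial trace over either of its two sites.

\begin{definition}[Correlation functions]
The spin and current correlation functions are
\[
C(x,t)=\langle\sigma_x^3(t)\,\sigma_0^3\rangle,\qquad K(x,t)=\langle j_x(t)\,j_0\rangle .
\]
The mean square displacement and the regularized Green--Kubo integral are
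\[
\Sigma(t)=\sum_{x\in\mathbb Z}x^2\,C(x,t),\qquad
D(\eps)=\int_0^\infty e^{-\eps t}\sum_{x\in\mathbb Z}K(x,t)\,dt\qquad(\eps>0).
\]
\end{definition}

\subsection{Basic properties}

For a wave number $k\in[-\pi,\pi]$ we set $q=|1-e^{\ii k}|=2|\sin(k/2)|$.

\begin{proposition}[Spectral representation]\label{prop:spec}
For each $k$ there are even positive measures $\nu_k$ and $\mu_k$ on $\mathbb R$, of mass $1$ and $2$ respectively, such that
\begin{equation}\label{eq:spec}
\sum_xe^{\ii kx}C(x,t)=\int e^{\ii\omega t}\nu_k(d\omega),\qquad
\sum_xe^{\ii kx}K(x,t)=\int e^{\ii\omega t}\mu_k(d\omega).
\end{equation}
They are related by
\begin{equation}\label{eq:numu}
\omega^2\,\nu_k(d\omega)=q^2\,\mu_k(d\omega).
\end{equation}
Moreover
\begin{equation}\label{eq:SigmaD}
\Sigma(t)=\int\frac{2(1-\cos\omega t)}{\omega^2}\,\mu_0(d\omega),\qquad
D(\eps)=\int\frac{\eps}{\eps^2+\omega^2}\,\mu_0(d\omega).
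\end{equation}
\end{proposition}

These facts are standard, and we recall their proof in Section~\ref{sec:limit}. The probability measure $\nu_k$ is the dynamical structure factor.

\begin{definition}[Line width and Drude weight]
The line width at wave number $k$ and the spin Drude weight are
\[
\Gamma(k)=\int|\omega|\,\nu_k(d\omega),\qquad
\mathcal D=\lim_{t\to\infty}\frac1t\int_0^t\sum_xK(x,\tau)\,d\tau=\mu_0(\{0\}).
\]
\end{definition}

The KPZ prediction is $\Sigma(t)\asymp t^{4/3}$, $\Gamma(k)\asymp|k|^{3/2}$ and $D(\eps)\asymp\eps^{-1/3}$.

\subsection{Main results}

Our main result consists of two lower bounds with the predicted exponents.

\begin{theorem}[Superdiffusion]\label{thm:lower}\leavevmode
\begin{itemize}
\item[(i)] For all $t\ge1$,
\begin{equation}\label{eq:main1}
\int_0^t\frac{\Sigma(\tau)}{\tau^2}\,d\tau\ge\frac{t^{1/3}}{14}.
\end{equation}
In particular $\limsup_{t\to\infty}t^{-4/3}\,\Sigma(t)\ge1/42$.
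\item[(ii)] For all $k\in[-\pi,\pi]$,
\begin{equation}\label{eq:main2}
\Gamma(k)\ge\frac{q^{3/2}}{\sqrt6}.
\end{equation}
Moreover $\liminf_{k\to0}|k|^{-3/2}\,\Gamma(k)\ge1/\sqrt2$.
\end{itemize}
\end{theorem}

In the opposite direction, the current has little weight at low frequency, uniformly in $k$.

\begin{theorem}[Absence of ballistic transport]\label{thm:upper}
For all $k\in[-\pi,\pi]$ and $\eps>0$,
\begin{equation}\label{eq:main3}
\mu_k\big((-\eps,\eps)\big)\le15\,\eps^{2/7}.
\end{equation}
Consequently $\mathcal D=0$, and
\[
\Sigma(t)\le22\,t^{12/7}\quad(t>0),\qquad\qquad\Gamma(k)\le22\,q^{7/6}.
\]
\end{theorem}

\begin{remark}[Dynamical exponent]
If $\Sigma(t)=t^{2/z+o(1)}$ as $t\to\infty$, or if $\Gamma(k)=|k|^{z+o(1)}$ as $k\to0$, the two theorems give $7/6\le z\le3/2$.
\end{remark}

Combining the two proofs, we find that the Green--Kubo integral diverges in the full limit $\eps\to0$, and not only along a subsequence.

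\begin{corollary}[Divergence of the diffusion constant]\label{cor:GK}
There is $c_0>0$ such that for all $0<\eps\le1$
\[
c_0\,\eps^{-1/11}\le D(\eps)\le36\,\eps^{-5/7}.
\]
\end{corollary}

\subsection{Discussion and open problems}

\paragraph{Comparison to earlier lower bounds.}
The closest earlier result is due to Prosen \cite{Prosen14}. He showed that a quadratically extensive operator, conserved up to boundary terms, gives a positive lower bound on the diffusion constant, and he applied this to the Heisenberg chain. Medenjak, Karrasch and Prosen \cite{MKP} bounded the diffusion constant by the curvature of the Drude weight as a function of the magnetization. Ilievski, De Nardis, Medenjak and Prosen \cite{IDMP} evaluated this curvature within generalized hydrodynamics and found that it diverges at the isotropic point. Doyon \cite{Doyon} obtained bounds on superdiffusive exponents by hydrodynamic projections, under clustering assumptions suggested by the phenomenology. Theorem~\ref{thm:lower} is unconditional and has the predicted exponent.

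\paragraph{The Drude weight.}
Its vanishing at the isotropic point was obtained from the Bethe ansatz in \cite{Zotos,CPC}. Mazur-type inequalities bound the Drude weight only from below, so they cannot give this result. We are not aware of an earlier proof that avoids the string hypothesis, or of an earlier power-law bound such as \eqref{eq:main3}.

\paragraph{Proof strategy.}
We attach $n$ auxiliary spins to a finite chain and move them, one at a time, from the left end to the right end. This produces a sequence of unitarily equivalent Hamiltonians
\begin{equation}\label{eq:diagram}
H_0\ \xrightarrow{\ T^{[1]}\ }\ H_1\ \xrightarrow{\ T^{[2]}\ }\ \cdots\ \xrightarrow{\ T^{[n]}\ }\ H_n
\end{equation}
which differ only at the boundaries. Pulling the current back along \eqref{eq:diagram} gives operators $J_0,\dots,J_n$. All of them have the spectral measure $\mu_k$ in the thermodynamic limit, and their differences are time derivatives.

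For the lower bounds we take $n=1$, so that $J_1-J_0=2\,dA/dt$. The overlap of $A$ with $J_0$ is of order $s$. Frequencies $|\omega|>1/t$ contribute at most $\int_{|\omega|>1/t}|\omega|^{-1}d\mu_0$ to it. The remaining frequencies contribute at most of order $s^2\mu_0([-1/t,1/t])^{1/2}$. For $s\approx t^{1/3}$ these two terms cannot both be small. For the upper bound we average the $n+1$ almost orthogonal operators $J_m$.

\paragraph{Sources of the method.}
The use of a non-local charge to conjugate chains with different boundaries is taken from \cite{FG}. The algebra of Section~\ref{sec:transf} is classical \cite{Sutherland,Faddeev}, and open chains with a boundary impurity are known to be integrable \cite{FZ}. Auxiliary spins of arbitrary size were introduced into transport theory through the quasilocal charges, reviewed in \cite{IMPZ}. Our choice $s\approx t^{1/3}$ is the size of the bound states that dominate transport in the kinetic theory of Gopalakrishnan and Vasseur \cite{GV}. Bounding the Laplace transform of a current correlation by test functions is familiar from stochastic models \cite{LQSY}. What is new here is the comparison of the current with its transformed copies, in Propositions~\ref{prop:orth} and~\ref{prop:ineq}.

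\paragraph{What remains open.}
We do not prove the upper bound $\Sigma(t)=O(t^{4/3})$, so we obtain $z\le3/2$ but not $z=3/2$. The lower bound of order $t^{4/3}$ holds in the averaged form \eqref{eq:main1} and along a sequence of times, and we do not prove it for every $t$. The exponents $2/7$ and $1/11$ are not expected to be optimal. Finite temperature and the shape of the scaling function are not treated.

\section{Algebraic description}\label{sec:alg}

We work on the sites $1,\dots,N$, with $N\ge2$, and write $H=H_{[1,N]}$. The symbol $\E_x$ denotes the normalized partial trace over site $x$. It is the orthogonal projection onto the operators that act trivially on that site.

\subsection{The auxiliary spin}

Let $\vec S=(S^1,S^2,S^3)$ be an additional spin of size $s\in\{1,\frac32,2,\dots\}$, so that $[S^a,S^b]=\ii\sum_c\epsilon_{abc}S^c$ and $\vec S^{\,2}=s(s+1)$. From now on the normalized trace includes the auxiliary spins. We set
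\begin{equation}\label{eq:param}
\ell=\tfrac43\,s(s+1),\qquad u=\tfrac12\sqrt{\ell-1},\qquad\rho=1-\frac1\ell .
\end{equation}
The values $\ell=\frac83,5,8,\dots$ obtained in this way are called \emph{admissible}. They satisfy $\ell-1\ge\frac58\ell$, and for every $y\ge1$ there is an admissible $\ell$ in $[y,\frac83y]$. We have $(S^a,S^b)=\frac\ell4\delta_{ab}$, and the operators
\[
Q^{ab}=\tfrac12(S^aS^b+S^bS^a)-\tfrac\ell4\,\delta_{ab}
\]
have zero trace. The Lax operator at site $x$ is
\begin{equation}\label{eq:Lax}
R_x=\frac{u+\ii X_x}{\sqrt\ell},\qquad X_x=\vec\sigma_x\cdot\vec S+\tfrac12 .
\end{equation}
Since $X_x^2=(s+\frac12)^2$ and $u^2+(s+\frac12)^2=\ell$, it is unitary. It is also rotation invariant, that is, it commutes with $\vec\sigma_x+2\vec S$.

\begin{lemma}[Scattering off one site]\label{lem:scatter}
Omitting the site index, we have
\begin{equation}\label{eq:scatter}
R^*S^aR=\rho\,S^a+\frac12\,\sigma^a+\frac u\ell\,(\vec S\times\vec\sigma)^a-\frac1\ell\sum_bQ^{ab}\sigma^b
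\end{equation}
and
\begin{equation}\label{eq:leak}
\E(R^*\sigma^aR)=\E(R\,\sigma^aR^*)=\frac2\ell\,S^a .
\end{equation}
\end{lemma}

\begin{proof}
From $[S^a,X]=\ii(\vec\sigma\times\vec S)^a$ we get
\[
R^*S^aR=S^a+R^*[S^a,R]=S^a+\frac1\ell\,(-u+\ii X)(\vec\sigma\times\vec S)^a .
\]
The product rule for Pauli matrices and the identity $\vec S\times\vec S=\ii\vec S$ give
\begin{align*}
X(\vec\sigma\times\vec S)^a
&=\tfrac12(\vec\sigma\times\vec S)^a+\ii S^a+\ii S^a(\vec\sigma\cdot\vec S)-\ii s(s+1)\sigma^a\\
&=\ii\Big(S^a+\sum_bQ^{ab}\sigma^b-\frac\ell2\,\sigma^a\Big).
\end{align*}
In the second line we used $S^a(\vec\sigma\cdot\vec S)=\sum_bQ^{ab}\sigma^b+\frac\ell4\sigma^a+\frac\ii2(\vec\sigma\times\vec S)^a$ and $s(s+1)=\frac34\ell$. This proves \eqref{eq:scatter}.

By rotation invariance $R^*\sigma^aR=\sigma^a+2S^a-2R^*S^aR$, whose partial trace is $2(1-\rho)S^a$. Replacing $R$ by $R^*$ amounts to changing the sign of $u$, which does not affect this partial trace.
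\end{proof}

\subsection{The non-local transformation}\label{sec:transf}

Let $T_0=1$, $T_x=R_x\cdots R_1$ and $T=T_N$.

\begin{proposition}[Moving a boundary term]\label{prop:T}
The unitary operator $T$ satisfies
\begin{equation}\label{eq:T}
\Big(H+\frac{X_N}\ell\Big)\,T=T\,\Big(H+\frac{X_1}\ell\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $P=P_{x,x+1}$. By \eqref{eq:cross},
\[
[X_x,X_{x+1}]=\ii(\vec\sigma_x\times\vec\sigma_{x+1})\cdot\vec S=(X_{x+1}-X_x)P .
\]
Therefore
\[
\ii[P,R_{x+1}R_x]=\ii[R_x,R_{x+1}]P=\frac\ii\ell\,(X_x-X_{x+1})=\frac{R_x-R_{x+1}}{\sqrt\ell}.
\]
Let $T^{\widehat x}$ be the product $T$ with the factor $R_x$ omitted. We have shown that $\ii[P_{x,x+1},T]=\ell^{-1/2}(T^{\widehat{x+1}}-T^{\widehat x})$. The sum over $x$ telescopes to
\[
\ii[H,T]=\frac{R_N^*T-TR_1^*}{\sqrt\ell}=-\frac\ii\ell\,(X_NT-TX_1).\qedhere
\]
\end{proof}

\begin{remark}[Relation to the non-local charge]
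The proof works for any real $u$, with $\ell=u^2+(s+\frac12)^2$. If \eqref{eq:T} is expanded for large $u$ at fixed $s$, the order $u^{-2}$ gives
\[
\ii[H,\vec Y]=2(\vec\sigma_1-\vec\sigma_N),\qquad\vec Y=\sum_{x<y}\vec\sigma_x\times\vec\sigma_y .
\]
This is the spin-$1/2$ version of the bulk identity for the charge $Q_+$ in \cite[Section~5.2]{FG}. We keep all orders because we need the transformation to be unitary.
\end{remark}

\subsection{Static correlations}

The auxiliary spin after $x$ scatterings is $\vec S_x=T_x^*\,\vec S\,T_x$. It acts trivially on the sites $y>x$.

\begin{lemma}[Correlations of the auxiliary spin]\label{lem:static}
For $1\le x,y\le N-1$,
\begin{equation}\label{eq:static}
(\sigma_x^a,S_x^b)=\frac12\,\delta_{ab},\qquad
(S_y^3,S_x^3)=\frac\ell4\,\rho^{|x-y|},\qquad
(j_y,S_x^3)=\frac u\ell\,\rho^{\,x-y-1}\,\mathbf 1_{\{x>y\}} .
\end{equation}
\end{lemma}

\begin{proof}
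Set $Q_x^{ab}=T_x^*Q^{ab}T_x$. Conjugating \eqref{eq:scatter} by $T_{x-1}$ gives
\begin{equation}\label{eq:rec}
S_x^a=\rho\,S_{x-1}^a+\frac12\,\sigma_x^a+\frac u\ell\,(\vec S_{x-1}\times\vec\sigma_x)^a-\frac1\ell\sum_bQ_{x-1}^{ab}\sigma_x^b .
\end{equation}
The first identity follows because $\vec S_{x-1}$ and $Q_{x-1}$ have zero trace and act trivially on site $x$. The second follows from $\E_xS_x^3=\rho S_{x-1}^3$ and $\|S_x^3\|^2=\ell/4$.

For $x\le y$ the operator $S_x^3$ acts trivially on site $y+1$, so it is orthogonal to $j_y$. For $x=y+1$ we use \eqref{eq:rec}. Its first two terms are orthogonal to $j_y$. The last one does not contribute either. Indeed $(\sigma_y^c,Q_y^{ab})$ is a rotation invariant tensor, hence a multiple of $\epsilon_{abc}$, and it is symmetric in $a,b$, hence zero. The third term contributes
\[
\frac u\ell\,\big[(\sigma_y^1,S_y^1)+(\sigma_y^2,S_y^2)\big]=\frac u\ell .
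\]
For $x>y+1$ each further site gives a factor $\rho$, again by $\E_xS_x^3=\rho S_{x-1}^3$.
\end{proof}

For a fixed wave number $k$ we define
\begin{equation}\label{eq:JA}
J=\sum_{x=1}^{N-1}e^{\ii kx}j_x,\qquad A=\sum_{x=1}^{N-1}e^{\ii kx}S_x^3 .
\end{equation}
We sum the geometric series in \eqref{eq:static}, using $\frac{1+\rho}{1-\rho}=2\ell-1$ and $\ell^2|1-\rho e^{\ii k}|^2=1+\ell(\ell-1)q^2$. The result is
\begin{equation}\label{eq:overlap}
\|A\|^2\le\frac{N\ell^2}2,\qquad\qquad
\lim_{N\to\infty}\frac{|(J,A)|}N=\frac12\sqrt{\frac{\ell-1}{1+\ell(\ell-1)q^2}} .
\end{equation}

\section{The sequence of similarity transformations}\label{sec:seq}

We now take $n\ge1$ auxiliary spins of the same size $s$. A superscript $[m]$ indicates that an operator of Section~\ref{sec:alg} is built from the $m$-th of them. We put
\[
U_0=1,\qquad U_m=T^{[m]}\cdots T^{[1]} .
\]

\subsection{Copies of the current}

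Define boundary terms recursively, starting from $B_n^L=0$ and $B_0^R=0$, by
\[
B_{m-1}^L=\frac{X_1^{[m]}}\ell+R_1^{[m]*}B_m^LR_1^{[m]},\qquad
B_m^R=\frac{X_N^{[m]}}\ell+R_N^{[m]}B_{m-1}^RR_N^{[m]*}.
\]
These operators are self-adjoint and rotation invariant, and their operator norms are bounded uniformly in $N$. The term $B_m^L$ acts on site $1$ and on the auxiliary spins $m+1,\dots,n$. The term $B_m^R$ acts on site $N$ and on the auxiliary spins $1,\dots,m$. The Hamiltonians in \eqref{eq:diagram} are
\[
H_m=B_m^L+H+B_m^R,\qquad 0\le m\le n .
\]
We write $\cL O=[H_0,O]$. The map $\cL$ is self-adjoint for the scalar product $(\cdot,\cdot)$.

\begin{proposition}[Transformation of the current]\label{prop:copies}
For $1\le m\le n$ we have $H_0=U_m^*H_mU_m$, and for $1\le x\le N-1$
\begin{equation}\label{eq:local}
U_m^*j_xU_m-U_{m-1}^*j_xU_{m-1}=2\ii\,\cL\big(U_{m-1}^*S_x^{3,[m]}U_{m-1}\big).
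\end{equation}
In particular the operators $J_m=U_m^*JU_m$ and $A_m=U_{m-1}^*A^{[m]}U_{m-1}$ satisfy
\begin{equation}\label{eq:cob}
J_m-J_{m-1}=2\ii\,\cL A_m .
\end{equation}
\end{proposition}

\begin{proof}
The term $B_m^L$ commutes with $R_x^{[m]}$ for $x\ge2$, and $B_{m-1}^R$ commutes with $R_x^{[m]}$ for $x\le N-1$. Hence
\[
B_m^L\,T^{[m]}=T^{[m]}\,R_1^{[m]*}B_m^LR_1^{[m]},\qquad
R_N^{[m]}B_{m-1}^RR_N^{[m]*}\,T^{[m]}=T^{[m]}\,B_{m-1}^R .
\]
Adding these identities to \eqref{eq:T} gives $H_mT^{[m]}=T^{[m]}H_{m-1}$. This proves the first claim.

Consider next the magnetization to the right of $x$, including the auxiliary spins that have already been moved:
\[
M_{x,m}=\sum_{y=x+1}^N\sigma_y^3+2\sum_{p=1}^mS^{3,[p]} .
\]
The only term of $H_m$ that does not commute with $M_{x,m}$ is $P_{x,x+1}$. So $\ii[H_m,M_{x,m}]=j_x$, and therefore
\begin{equation}\label{eq:jm}
U_m^*j_xU_m=\ii\,\cL\big(U_m^*M_{x,m}U_m\big).
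\end{equation}
The factors $R_y^{[m]}$ with $y>x$ commute with $M_{x,m}$, and those with $y\le x$ commute with $M_{x,m-1}$. Thus
\[
T^{[m]*}M_{x,m}T^{[m]}=M_{x,m-1}+2S_x^{3,[m]} .
\]
We conjugate this identity by $U_{m-1}$, apply $\ii\cL$, and use \eqref{eq:jm} for $m$ and for $m-1$. The result is \eqref{eq:local}.
\end{proof}

\subsection{The thermodynamic limit}\label{sec:limit}

\begin{proof}[{\bf Proof of Proposition \ref{prop:spec}}]
The trace factorizes over disjoint sets of sites. By \eqref{eq:LR}, the functions $C$ and $K$ therefore decay exponentially in $x$, locally uniformly in $t$. The second sum in \eqref{eq:spec} is continuous in $t$ and equals $\lim_NN^{-1}(J,J(t))$, so it is positive definite. Bochner's theorem gives $\mu_k$, and $\nu_k$ is obtained in the same way. Reflection symmetry makes the real functions $C$ and $K$ even in $x$. The sums in \eqref{eq:spec} are then real, and the measures are even.

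Stationarity and \eqref{eq:cont} give
\[
\partial_t^2C(x,t)=K(x+1,t)-2K(x,t)+K(x-1,t).
\]
The Fourier transform of this equation is \eqref{eq:numu}. Multiplying it by $x^2$ and summing gives $\Sigma''(t)=2\int\cos(\omega t)\,\mu_0(d\omega)$. Since $\Sigma(0)=\Sigma'(0)=0$, the first formula in \eqref{eq:SigmaD} follows. The second is immediate from \eqref{eq:spec}.
\end{proof}

\begin{lemma}[All copies have the same spectral measure]\label{lem:limit}
Fix $s$, $n$, $k$ and $0\le m\le n$. As $N\to\infty$, the spectral measure of $\cL$ in the vector $N^{-1/2}J_m$ converges weakly to $\mu_k$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:copies}, the Fourier transform of this measure is
\[
\frac1N\,(J_m,e^{\ii t\cL}J_m)=\frac1N\sum_{x,y=1}^{N-1}e^{\ii k(x-y)}\big\langle j_y\,e^{\ii tH_m}j_xe^{-\ii tH_m}\big\rangle .
\]
Regard the first $m$ auxiliary spins as part of site $N$, and the others as part of site $1$. Then $H_m$ is a nearest neighbour Hamiltonian to which \eqref{eq:LR} applies, with constants independent of $N$.

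Fix $t$. Each expectation in the sum is $O(e^{-|x-y|})$. If $x$ is at distance more than $r+2$ from both ends, it differs from $K(x-y,t)$ by $O(e^{-r})$. Letting $N\to\infty$ and then $r\to\infty$, we find that the expression converges to $\sum_xe^{\ii kx}K(x,t)$. L\'evy's continuity theorem completes the proof.
\end{proof}

\subsection{Almost orthogonality of the copies}

This subsection is needed only for Theorem~\ref{thm:upper} and Corollary~\ref{cor:GK}. Fix $m\ge1$. Lax operators with different sites and different auxiliary spins commute, so we can regroup $U_m$ by sites:
\[
U_m=\cT_N,\qquad\cT_x=\cR_x\cdots\cR_1,\qquad\cR_x=R_x^{[m]}\cdots R_x^{[1]} .
\]
The operators
\[
\psi^a=\E_x(\cR_x^*\sigma_x^a\cR_x),\qquad\tilde\psi^a=\E_x(\cR_x\sigma_x^a\cR_x^*)
\]
act only on the auxiliary spins and do not depend on $x$.

\begin{lemma}[Transfer to the auxiliary spins]\label{lem:psi}
We have $\|\psi^a\|^2\le m/\ell$ and $\|\tilde\psi^a\|^2\le m/\ell$.
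\end{lemma}

\begin{proof}
Omit the site index and write $\cR=\cR'R^{[1]}$. We expand
\[
\cR'^*\sigma^a\cR'=\psi'+\sum_bf_b\,\sigma^b ,
\]
where $\psi'$ and $f_b$ act on the auxiliary spins $2,\dots,m$. The left side has norm one, so $\sum_b\|f_b\|^2\le1$. Conjugating by $R^{[1]}$ and using \eqref{eq:leak}, we get
\[
\psi^a=\psi'+\frac2\ell\sum_bf_b\,S^{b,[1]} .
\]
The four terms are orthogonal, hence $\|\psi^a\|^2\le\|\psi'\|^2+1/\ell$. Since $\psi'$ is the operator $\psi^a$ for $m-1$ auxiliary spins, the claim follows by induction. For $\tilde\psi^a$ one removes $R^{[m]}$ instead of $R^{[1]}$.
\end{proof}

The next lemma is the reason for the value of $u$ chosen in \eqref{eq:param}.

\begin{lemma}[The same bond]\label{lem:diag}
For $1\le x\le N-1$ we have $(j_x,U_m^*j_xU_m)=0$.
\end{lemma}

\begin{proof}
The factors $\cR_y$ with $y\notin\{x,x+1\}$ commute with $j_x$ and drop out of the scalar product. So we may assume $N=2$ and $x=1$. For an operator $O$ on the two sites, let $\Theta(O)$ be the normalized partial trace of $T^*OT$ over the auxiliary spin. Tracing out the auxiliary spins one after the other gives
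\[
(j_1,U_m^*j_1U_m)=(j_1,\Theta^mj_1).
\]
The map $\Theta$ commutes with rotations, and the vector operators on two sites are spanned by $\vec\sigma_1$, $\vec\sigma_2$ and $\vec\sigma_1\times\vec\sigma_2$. Hence
\[
\Theta j_1=\alpha\,j_1+\beta_1\sigma_1^3+\beta_2\sigma_2^3 .
\]
First, $\beta_2=(T\sigma_2^3T^*,j_1)=0$, because $T\sigma_2^3T^*=R_2\sigma_2^3R_2^*$ acts trivially on site $1$. Next, \eqref{eq:local} with $n=1$ reads
\[
T^*j_1T=j_1+2\ii\,[P_{1,2}+X_1/\ell,\,S_1^3].
\]
The commutator $[X_1,S_1^3]$ acts trivially on site $2$, so it is orthogonal to $j_1$. By \eqref{eq:cross} we have $\ii[P_{1,2},j_1]=2(\sigma_1^3-\sigma_2^3)$. Using \eqref{eq:static}, we find
\[
2\alpha=(j_1,T^*j_1T)=2-4\,(\sigma_1^3-\sigma_2^3,\,S_1^3)=0 .
\]
Thus $\Theta j_1$ acts trivially on site $2$. The map $\Theta$ preserves this property, so $\Theta^mj_1$ is orthogonal to $j_1$.
\end{proof}

\begin{proposition}[Almost orthogonality]\label{prop:orth}
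For all $k$ and $0\le m'<m\le n$,
\begin{equation}\label{eq:orth}
|(J_{m'},J_m)|\le\frac{2N(m-m')}\ell .
\end{equation}
\end{proposition}

\begin{proof}
Since $U_mU_{m'}^*=T^{[m]}\cdots T^{[m'+1]}$, it suffices to treat $m'=0$. For $1\le x,y\le N-1$ define
\[
F_x=\cT_x^*\,(\vec{\tilde\psi}\times\vec\sigma_{x+1})^3\,\cT_x,\qquad
G_y=\cT_y^*\,(\vec\sigma_y\times\vec\psi)^3\,\cT_y .
\]
By Lemma~\ref{lem:psi}, their squared norms are at most $2m/\ell$.

\paragraph{Orthogonality.}
The operator $F_x$ satisfies $\E_{x+1}F_x=0$. The operators $F_{x'}$ with $x'<x$, and $G_y$ with $y\le x$, act trivially on site $x+1$. They are therefore orthogonal to $F_x$.

For $y<y'$, the operator $\cT_yG_y\cT_y^*$ has zero partial trace over site $y$, whereas $\cT_yG_{y'}\cT_y^*$ acts trivially on that site. Hence $(G_y,G_{y'})=0$.

\paragraph{Reduction to $F$ and $G$.}
We claim that for all $x,y$
\begin{equation}\label{eq:FG}
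(j_x,U_m^*j_yU_m)=(F_x,G_y).
\end{equation}
For $y\le x$ the right side vanishes, as we have just seen. The left side vanishes for $y=x$ by Lemma~\ref{lem:diag}. It vanishes for $y<x$ because $U_m^*j_yU_m=\cT_{y+1}^*j_y\cT_{y+1}$ acts trivially on site $x+1$.

Now let $y>x$. Then $j_x$ acts trivially on site $y+1$, and $\E_{y+1}(U_m^*j_yU_m)=G_y$. So the left side of \eqref{eq:FG} equals
\[
(j_x,G_y)=(\cT_xj_x\cT_x^*,\,\cT_xG_y\cT_x^*)=(\cR_xj_x\cR_x^*,\,\cT_xG_y\cT_x^*).
\]
The second argument acts trivially on site $x$. We may therefore replace the first argument by
\[
\E_x(\cR_xj_x\cR_x^*)=(\vec{\tilde\psi}\times\vec\sigma_{x+1})^3=\cT_xF_x\cT_x^* .
\]
This proves \eqref{eq:FG}.

\paragraph{Conclusion.}
By \eqref{eq:FG} we have $(J_0,J_m)=\big(\sum_xe^{\ii kx}F_x,\sum_ye^{\ii ky}G_y\big)$. By orthogonality each of the two sums has squared norm at most $2Nm/\ell$. The Cauchy--Schwarz inequality gives \eqref{eq:orth}.
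\end{proof}

\section{Proof of the results}\label{sec:proofs}

\paragraph{Section organization.}
All lower bounds follow from one inequality for $\mu_k$, which we establish in Section~\ref{sec:ineq}. Theorem~\ref{thm:lower} is deduced from it in Section~\ref{sec:pf-lower}. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:pf-upper} and Corollary~\ref{cor:GK} in Section~\ref{sec:pf-GK}.

\subsection{An inequality for the spectral measure}\label{sec:ineq}

\begin{proposition}[Basic inequality]\label{prop:ineq}
Let $g:\mathbb R\to\mathbb R$ be odd and continuous, with $\omega g(\omega)$ bounded. For every $k$ and every admissible $\ell$,
\begin{equation}\label{eq:ineq}
\sqrt{\frac{\ell-1}{1+\ell(\ell-1)q^2}}\ \le\ \int|g|\,d\mu_k+\ell\,\Big(2\int\big(1-\omega g(\omega)\big)^2\,\mu_k(d\omega)\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Take $n=1$, so that $J_0=J$ and $A_1=A$. Since $\cL$ is self-adjoint, \eqref{eq:cob} gives
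\begin{align*}
2(J,A)&=2\big((1-\cL g(\cL))J,\,A\big)+2\big(g(\cL)J,\,\cL A\big)\\
&=2\big((1-\cL g(\cL))J,\,A\big)-\ii\,\big(g(\cL)J_0,\,J_1\big)+\ii\,\big(g(\cL)J_0,\,J_0\big).
\end{align*}
We divide by $N$ and let $N\to\infty$, using Lemma~\ref{lem:limit} for each term. By \eqref{eq:overlap}, the modulus of the left side converges to the left side of \eqref{eq:ineq}.

The first term on the right is at most $\ell\sqrt{2N}\,\|(1-\cL g(\cL))J\|$ in modulus, again by \eqref{eq:overlap}. This gives the last term of \eqref{eq:ineq}. For the second term we use
\[
\big|\big(g(\cL)J_0,J_1\big)\big|\le\big\||g|^{1/2}(\cL)J_0\big\|\;\big\||g|^{1/2}(\cL)J_1\big\| .
\]
Both spectral measures converge to $\mu_k$, so this term contributes at most $\int|g|\,d\mu_k$. The third term converges to $\ii\int g\,d\mu_k$, which is zero because $\mu_k$ is even.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}: superdiffusion}\label{sec:pf-lower}

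\begin{proof}[{\bf Proof of item (i)}]
Set
\[
\Phi(t)=\int\min\big(t,|\omega|^{-1}\big)\,\mu_0(d\omega).
\]
We apply \eqref{eq:ineq} at $k=0$ with $g(\omega)=\omega/\max(\omega^2,t^{-2})$. This function satisfies
\[
|g|\le\min\big(t,|\omega|^{-1}\big),\qquad(1-\omega g)^2\le\mathbf 1_{\{|\omega|\le1/t\}}\le t^{-1}\min\big(t,|\omega|^{-1}\big).
\]
Hence
\begin{equation}\label{eq:Phi}
\sqrt{\ell-1}\le\Phi(t)+\ell\sqrt{2\Phi(t)/t}.
\end{equation}
Choose an admissible $\ell=y\,t^{2/3}$ with $1\le y\le8/3$, and write $\Phi(t)=\varphi\,t^{1/3}$. Dividing \eqref{eq:Phi} by $\sqrt\ell$ gives
\[
\sqrt{5/8}\le\frac\varphi{\sqrt y}+\sqrt{2y\varphi}\le\varphi+\sqrt{16\varphi/3}.
\]
At $\varphi=1/12$ the right side equals $3/4$, which is less than $\sqrt{5/8}$. Therefore $\varphi>1/12$.

The function $2(1-\cos x)/x^2$ is non-negative, and it is at least $11/12$ for $|x|\le1$. So \eqref{eq:SigmaD} gives
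\[
\int_0^t\frac{\Sigma(\tau)}{\tau^2}\,d\tau\ge\frac{11}{12}\,\Phi(t)\ge\frac{11}{144}\,t^{1/3}\ge\frac{t^{1/3}}{14}.
\]
Finally, suppose that $\Sigma(\tau)\le b\,\tau^{4/3}$ for all large $\tau$. Since $\Sigma(\tau)\le2\tau^2$ for every $\tau$, the integral is then at most $3b\,t^{1/3}+O(1)$. Hence $b\ge1/42$.
\end{proof}

\begin{proof}[{\bf Proof of item (ii)}]
We may assume $k\ne0$. By \eqref{eq:numu} we then have $\mu_k(\{0\})=0$ and $\Gamma(k)=q^2\int|\omega|^{-1}\mu_k(d\omega)$. Apply \eqref{eq:ineq} with $g(\omega)=\omega/(\omega^2+\eps^2)$ and let $\eps\to0$. The last term tends to zero by dominated convergence, and $|g|\le|\omega|^{-1}$. Thus, for every admissible $\ell$,
\begin{equation}\label{eq:Gamma}
\Gamma(k)^2\ge\frac{q^4(\ell-1)}{1+\ell(\ell-1)q^2}=q^3\Big(\frac1{(\ell-1)q}+\ell q\Big)^{-1}.
\end{equation}
For $q\le1$ choose $\ell$ with $1\le\ell q\le8/3$. The bracket is then at most $\frac85+\frac83<6$. For $1\le q\le2$ choose $\ell=8/3$, for which it is at most $\frac35+\frac{16}3<6$. This proves \eqref{eq:main2}.

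The ratio of consecutive admissible values tends to one. As $k\to0$ we can therefore arrange that $\ell q\to1$, and the bracket tends to $2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}: absence of ballistic transport}\label{sec:pf-upper}

\begin{proof}[{\bf Proof of Theorem \ref{thm:upper}}]
The mass of $\mu_k$ is $2$, so we may assume $\eps\le1$. Consider the average $\bar J=\frac1{n+1}\sum_{m=0}^nJ_m$. Since $\|J_m\|^2\le2N$, Proposition~\ref{prop:orth} gives
\[
\|\bar J\|^2\le N\Big(\frac2{n+1}+\frac{2n}\ell\Big).
\]
By \eqref{eq:cob} and \eqref{eq:overlap}, we have $J=\bar J+\cL\bar A$ with
\[
\bar A=-\frac{2\ii}{n+1}\sum_{m=1}^n\sum_{p=1}^mA_p,\qquad\|\bar A\|^2\le n^2\|A\|^2\le\frac{Nn^2\ell^2}2 .
\]
Let $\Pi$ be the spectral projection of $\cL$ onto $(-\eps,\eps)$. Then $\|\Pi J\|^2\le2\|\bar J\|^2+2\eps^2\|\bar A\|^2$. The interval is open, so Lemma~\ref{lem:limit} implies
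\[
\mu_k\big((-\eps,\eps)\big)\le\liminf_{N\to\infty}\frac{\|\Pi J\|^2}N\le\frac4{n+1}+\frac{4n}\ell+\eps^2n^2\ell^2 .
\]
We choose $s=n=\lfloor\eps^{-2/7}\rfloor$, so that $\ell=\frac43n(n+1)\le\frac83n^2$. The right side is then at most
\[
\frac7{n+1}+8\eps^2n^6\le15\,\eps^{2/7}.
\]
This proves \eqref{eq:main3}, and letting $\eps\to0$ gives $\mathcal D=0$.

For the mean square displacement, \eqref{eq:SigmaD} and \eqref{eq:main3} yield
\[
\Sigma(t)\le\int\min\Big(t^2,\frac4{\omega^2}\Big)\mu_0(d\omega)=\int_{2/t}^\infty\frac8{r^3}\,\mu_0\big((-r,r)\big)\,dr\le70\,\Big(\frac t2\Big)^{12/7}\le22\,t^{12/7}.
\]
In the same way, for every $\delta>0$,
\begin{equation}\label{eq:tail}
\int_{|\omega|\ge\delta}\frac{\mu_k(d\omega)}{|\omega|}\le\int_\delta^\infty\frac{\mu_k((-r,r))}{r^2}\,dr\le21\,\delta^{-5/7}.
\end{equation}
By \eqref{eq:numu} this implies $\Gamma(k)\le\delta+21\,q^2\delta^{-5/7}$. We conclude by taking $\delta=q^{7/6}$ if $k\neq0$, and $\delta\to0$ if $k=0$.
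\end{proof}

\subsection{Proof of Corollary \ref{cor:GK}: the Green--Kubo integral}\label{sec:pf-GK}

\begin{proof}[{\bf Proof of Corollary \ref{cor:GK}}]
Split the integral for $D(\eps)$ in \eqref{eq:SigmaD} at $|\omega|=\eps$. By \eqref{eq:main3} and \eqref{eq:tail}, the two parts are at most $15\,\eps^{-5/7}$ and $21\,\eps^{-5/7}$. This is the upper bound.

For the lower bound we apply \eqref{eq:ineq} at $k=0$ with $g(\omega)=\omega/(\omega^2+\eps^2)$. For every $\delta>0$, \eqref{eq:SigmaD} and \eqref{eq:tail} give
\[
\int(1-\omega g)^2\,d\mu_0\le\eps D(\eps),\qquad
\int|g|\,d\mu_0\le\frac\delta\eps\,D(\eps)+21\,\delta^{-5/7}.
\]
Take $\delta=84^{7/5}\ell^{-7/10}$, so that $21\,\delta^{-5/7}=\frac14\sqrt\ell$. Since $\sqrt{\ell-1}\ge\frac34\sqrt\ell$, we obtain
\[
\frac12\sqrt\ell\le\frac\delta\eps\,D(\eps)+\ell\sqrt{2\eps D(\eps)} .
\]
One of the two terms on the right is at least $\frac14\sqrt\ell$. Hence
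\[
D(\eps)\ge\min\Big(\frac{\eps\,\ell^{6/5}}{4\cdot84^{7/5}},\ \frac1{32\,\eps\,\ell}\Big).
\]
For an admissible $\ell$ between $\eps^{-10/11}$ and $\frac83\eps^{-10/11}$, both entries are at least a constant times $\eps^{-1/11}$.
\end{proof}

\end{document}
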